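\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[body={5.5in,8in}, top=1.5in,left=1.50in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\Sy}{{\mathcal S_n}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Failure of unique continuation]{Failure of unique continuation for analytic fully nonlinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{unique continuation, fully nonlinear elliptic equation, singular set}
\subjclass[2020]{35B60, 35J60, 35D40}

\begin{abstract}
In all sufficiently high dimensions, we construct a real analytic, uniformly elliptic equation $F(D^2u)=0$ with two distinct viscosity solutions in a ball which coincide on an open set. Every derivative of $F$ is bounded. Thus the unique continuation theorem of Armstrong and Silvestre, which compares a solution with zero, does not extend to pairs of solutions. The two solutions branch along a H\"older graph, at no point of which are they twice differentiable. In particular, the singular set of a solution of a smooth uniformly elliptic equation can disconnect the domain.
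\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the question of whether a viscosity solution of a uniformly elliptic equation
\begin{equation}\label{Feq}
F(D^2u)=0
\end{equation}
in a connected domain of $\R^n$ is determined by its restriction to an open subset. Armstrong and Silvestre~\cite{AS} proved that the zero solution is determined in this way. If $F(0)=0$ and $F$ is $C^{1,1}$ near the origin, then a solution which vanishes on an open set, or just to infinite order at a point, vanishes identically. Their argument uses Savin's regularity theorem for small solutions~\cite{S}, and it has been extended to operators depending on $x$ in~\cite{B} and to parabolic equations in~\cite{BG}. For a nonlinear equation, however, the general question is about two solutions, and it does not reduce to the case in which one of them is zero. We show that the answer is negative, even if $F$ is real analytic.

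A counterexample has to be very singular. Suppose that $F$ is smooth, with bounded derivatives. By the theorem of Armstrong, Silvestre and Smart~\cite{ASS}, two solutions $u$ and $v$ are smooth outside a closed set of Hausdorff dimension at most $n-\ep$. There $u-v$ solves a linear equation with smooth coefficients, to which the classical theory \cite[Theorem 17.2.6]{H} applies. Unique continuation therefore holds unless the singular set disconnects the domain. In particular it holds if $n=2$ or if $F$ is convex or concave, since then there are no singularities \cite{N,CC}. Mooney~\cite{Mo} proved unique continuation for the Monge--Amp\`ere equation along these lines, by showing that the singular set has zero $(n-1)$-dimensional measure. The singular solutions of \eqref{Feq} found by Nadirashvili, Tkachev and Vl\u adu\c t \cite{NV1,NV2,NTV} are smooth away from a point, or away from a subspace of codimension at least five if variables are added. Chu~\cite{C} recently obtained much larger singular sets, but for operators which are only Lipschitz.

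\medskip

Let $\Sy$ be the space of real symmetric $n\times n$ matrices, with inner product $\tr(MN)$ and corresponding norm $|M|$. The gradient of a function $F:\Sy\to\R$ is then a symmetric matrix. Our operator has the following properties:
\begin{enumerate}
\item[(F1)] $F$ is uniformly elliptic: $\lambda I\le DF\le\Lambda I$ on $\Sy$, for some $0<\lambda\le\Lambda$;
\item[(F2)] $F(0)=0$;
\item[(F3)] $F$ is real analytic on $\Sy$, and $D^aF$ is bounded on $\Sy$ for every $a\ge1$.
\end{enumerate}

\medskip

The main result is as follows.

\begin{thm}\label{main}
Let $n\ge366$. There exist an operator $F$ satisfying (F1), (F2) and (F3), a H\"older continuous function $f:\R^{n-1}\to\R$ with $f(0)=0$, and two viscosity solutions $u$ and $v$ of \eqref{Feq} in $B_1\subset\R^n$, smooth away from the graph of $f$, such that
\begin{equation*}
u=v\ \ \text{in } B_1\cap\{x_n\le f(x')\},\qquad
D^2u\neq D^2v\ \ \text{everywhere in } B_1\cap\{x_n>f(x')\}.
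\end{equation*}
Neither solution is twice differentiable at any point of the graph, although $u-v\in C^2(B_1)$.
\end{thm}

We know of no earlier counterexample to unique continuation for a smooth, uniformly elliptic equation of the form \eqref{Feq}, nor of a solution of such an equation whose regular set is disconnected. In the linear counterexamples of Pli\'s~\cite{P} and Miller~\cite{Mi}, and in the Monge--Amp\`ere counterexample of Lu~\cite{L}, the equation depends on $x$ in a rough way. Here the roughness is created by the solution. The theorem of~\cite{AS} applies to our operator and to all its translates which vanish at the origin. Thus a solution of the same equation which agrees with a quadratic polynomial on an open set is equal to that polynomial.

\medskip

As in~\cite{NV1}, we first construct the solutions and then find an equation for them. This is possible when the difference of any two values of their Hessians is uniformly indefinite. The main task is to produce a function $\varphi=\sum_l\varphi_l$ with this property whose Hessian blows up along a whole hypersurface. Apart from a few auxiliary variables, we divide the coordinates into six blocks. In passing from $\varphi_l$ to $\varphi_{l+1}$, we multiply the frequency in four of the blocks by a large number $N$, hardly change it in the other two, and divide the amplitude by slightly more than $N$. The blocks take turns. After six steps each frequency has grown by about $N^4$ and the amplitude has decreased by about $N^6$, so the Hessian has grown by about $N^2$. On the supports of the later terms, $\varphi_l$ is nearly harmonic in a block which the next two steps leave alone. The variation of its Hessian in that block is then indefinite and dominates that of $\varphi_{l+1}$ and $\varphi_{l+2}$. We are therefore free to cut these terms off, and the supports shrink to the graph of a Weierstrass function. The second solution is obtained by adding to $\varphi$, on one side of the graph, a sum of waves of increasing frequency in alternating variables, in the spirit of \cite{P,Mi}.

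\medskip

We have not tried to optimize the dimension, and our method does not reach low dimensions. We also do not address the question raised in~\cite{AS} about the Pucci operators, which are not smooth.

\medskip

Section 2 explains how to pass from a set of Hessians to an analytic operator. The function $\varphi$ is constructed in Section 3, and Theorem~\ref{main} is proved in Section 4.

\section{Preliminaries}

For $0<\kappa\le1$, we call $M\in\Sy$ \emph{$\kappa$-indefinite} if it has an eigenvalue at least $\kappa|M|$ and an eigenvalue at most $-\kappa|M|$. If $M$ is $\kappa$-indefinite and $|N|\le\kappa|M|/2$, then $M+N$ is $\kappa/3$-indefinite. The Pucci operator
\begin{equation*}
\mathcal M^+(M):=\sup_{I\le A\le\Lambda I}\tr(AM)
\end{equation*}
is nonnegative on $\kappa$-indefinite matrices when $\Lambda=\sqrt n/\kappa$. We use the following two standard facts.

\begin{prop}\label{indef}
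(i) If $I\le A\le\Lambda I$ and $|\tr(AM)|\le\frac12|M|$, then $M$ is $\kappa$-indefinite for some $\kappa=\kappa(n,\Lambda)$.

(ii) If a linear subspace of $\Sy$ consists of $\kappa$-indefinite matrices, then it is orthogonal to a matrix $A$ with $I\le A\le(\sqrt n/\kappa)I$.
\end{prop}

\begin{proof}
For (i), split $M=M^+-M^-$ into positive and negative parts. Then $\tr(AM)\ge|M|-(1+\Lambda\sqrt n)|M^-|$, so $|M^-|\ge c|M|$. The same argument applies to $-M$. For (ii), the Hahn--Banach theorem extends the zero functional on the subspace to a functional $\tr(A\,\cdot\,)\le\mathcal M^+$. Testing with $\pm e\otimes e$ gives the bounds on $A$.
\end{proof}

The next result is a version of the extension lemma of~\cite{NV1} for unbounded sets, with control of all derivatives. An infimum formula like the one in the proof is also used in~\cite{C}.

\begin{prop}\label{extend}
Let $\cZ\subset\Sy$ be nonempty. Suppose that there are constants $\kappa$, $m$ and $C_a$ such that:
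\begin{enumerate}
\item[(a)] the difference of any two elements of $\cZ$ is $\kappa$-indefinite;
\item[(b)] for each $Z\in\cZ$ there is a smooth map $\Psi_Z:B_1\subset\R^m\to\Sy$ with $\Psi_Z(0)=Z$ and $|D^a\Psi_Z|\le C_a$ for $a\ge1$, such that $D\Psi_Z(0)e$ is $\kappa$-indefinite and of norm at least $\kappa|e|$ for every $e\in\R^m$, and
\begin{equation*}
\cZ\cap B(Z,\kappa r)\subseteq\Psi_Z(B_r),\qquad 0<r\le1.
\end{equation*}
\end{enumerate}
Then there is $F\in C^\infty(\Sy)$ such that $F=0$ on $\cZ$, $DF\ge\frac14I$, and $D^aF$ is bounded for every $a\ge1$.
\end{prop}

\begin{proof}
Write $d:=\dist(\cdot,\cZ)$ and $G(M):=\inf_{Z\in\cZ}\mathcal M^+(M-Z)$. By (a), $G$ is finite and vanishes on $\cZ$. It is Lipschitz, and $DG\ge I$ almost everywhere. Its mollification $G^\ep$ at scale $\ep$ has bounded derivatives and satisfies $DG^\ep\ge I$ and $|G^\ep|\le C(d+\ep)$.

Fix $Z\in\cZ$. Let $\pi$ be the orthogonal projection onto the range $\mathcal T$ of $D\Psi_Z(0)$, and let $A\perp\mathcal T$ be given by Proposition~\ref{indef}(ii). By (b) and the inverse function theorem, there is $r>0$ such that $\cZ\cap B(Z,r)$ lies in a graph $\{Z+T+g(T):T\in\mathcal T,\ |T|<r\}$. Here $g$ takes values in $\mathcal T^\perp$ and satisfies $g(0)=0$ and $Dg(0)=0$. Both $r$ and the bounds on the derivatives of $g$ are independent of $Z$. The function
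\begin{equation*}
G_Z(M):=\tr\big(A\,[M-Z-g(\pi(M-Z))]\big)
\end{equation*}
vanishes on $\cZ\cap B(Z,r)$. After decreasing $r$, we have $DG_Z\ge\frac12I$ in $B(Z,r)$.

Take a maximal $r/4$-separated subset $\{Z_j\}$ of $\cZ$ and a partition of unity $\{\psi_j\}$ on $\{d<r/4\}$, with $\supp\psi_j\subset B(Z_j,3r/4)$ and with uniform bounds on the derivatives. Set $\widetilde G:=\sum_j\psi_jG_{Z_j}$. Since $|G_{Z_j}|\le Cd$ on $\supp\psi_j\cap\{d<r/4\}$, we have
\begin{equation*}
|\widetilde G|\le Cd\quad\text{and}\quad D\widetilde G\ge(\tfrac12-Cd)I\quad\text{in }\{d<r/4\}.
\end{equation*}
Let $0<\delta<r/4$. If $\ep$ is small enough, then by mollifying a piecewise linear function of $\log d$ we obtain a smooth function $0\le\chi\le1$, with bounded derivatives, such that $\chi=1$ on $\{d\le\ep\}$, $\chi=0$ on $\{d\ge\delta\}$ and $|D\chi|\le\delta/d$. Put $F:=\chi\widetilde G+(1-\chi)G^\ep$. On the support of $D\chi$ we have $|\widetilde G-G^\ep|\le Cd$. Hence $DF\ge(\frac12-C\delta)I$, and it suffices to take $\delta$ small.
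\end{proof}

To make the operator analytic we use Whitney's method of successive Gaussian convolutions~\cite{W}, correcting the solutions at each stage. In order to treat several solutions at once, we let $\cN$ be the disjoint union of finitely many open subsets of a ball $B_{2\rho}\subset\R^n$, repetitions being allowed. For $r<2\rho$, we write $\cN_r$ for the part of $\cN$ which lies over $\overline B_r$.

\begin{prop}\label{analytic}
Let $F\in C^\infty(\Sy)$ satisfy (F1), with $D^aF$ bounded for every $a\ge1$, and let $U\in C^\infty(\cN)$ solve $F(D^2U)=0$. Assume that $D^2U:\cN\to\Sy$ is an injective immersion whose restriction to each $\cN_r$ is proper. Then for every continuous function $\ep>0$ on $\cN$, there are $\widetilde F$ satisfying (F1) and (F3) and $\widetilde U\in C^\infty(\cN)$ such that
\begin{equation*}
\widetilde F(D^2\widetilde U)=0\ \text{ on }\cN_\rho,\qquad |D^a(\widetilde U-U)|\le\ep\ \text{ on }\cN\ \text{ for }a=0,1,2.
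\end{equation*}
\end{prop}

\begin{proof}
Fix radii $2\rho>\rho_0>\rho_1>\dots>\rho$. Starting from $F_0=F$, $U_0=U$ and $E_0=0$, we construct smooth uniformly elliptic operators $F_j$, functions $U_j\in C^\infty(\cN)$, and entire functions $E_j$ on the complexification of $\Sy$, real on $\Sy$. We require that $F_j=E_j$ on $\{M\in\Sy:|M|<j\}$, that $F_j(D^2U_j)=0$ on $\cN_{\rho_j}$, and that $D^2U_j$ be a proper injective immersion of $\cN_{\rho_j}$.

Given these for some $j$, choose $\psi\in C_c^\infty(\{|M|<j+2\})$ equal to $1$ on $\{|M|\le j+1\}$. Let $R:=\psi(F_j-E_j)$, and let $R^\delta$ be the convolution of $R$ with the Gaussian of variance $\delta$. Then $R^\delta$ is entire, and $R^\delta\to R$ in every $C^a(\Sy)$ as $\delta\to0$. If $j\ge1$, then also $R^\delta\to0$ uniformly on the complex ball of radius $j/2$. Indeed, $\operatorname{Re}\tr((M-N)^2)$ is bounded below by a positive constant for $M$ in that ball and $N\in\supp R\subseteq\{|N|\ge j\}$. The operator
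\begin{equation*}
F^\delta:=F_j+\psi(R^\delta-R)
\end{equation*}
equals $E_j+R^\delta$ on $\{|M|\le j+1\}$ and equals $F_j$ on $\{|M|\ge j+2\}$.

The set $\mathcal K:=\cN_{\rho_{j+1}}\cap\{|D^2U_j|\le j+2\}$ is compact. Choose a smooth open set $\mathcal D\supset\mathcal K$, compactly contained in the interior of $\cN_{\rho_j}$, and $\chi\in C_c^\infty(\mathcal D)$ equal to $1$ near $\mathcal K$. The linearized Dirichlet problem at $U_j$ has no zeroth order term, so it is uniquely solvable in $C^{2,\alpha}(\overline{\mathcal D})$ \cite[Theorem 6.14]{GT}. By the implicit function theorem and the Schauder estimates, for small $\delta$ there are solutions $V^\delta$ of $F^\delta(D^2V^\delta)=0$ in $\mathcal D$ which converge smoothly to $U_j$. Set $U^\delta:=U_j+\chi(V^\delta-U_j)$. Proper embeddings are stable under $C^1$-small perturbations with fixed compact support, so $D^2U^\delta$ is still a proper injective immersion of $\cN_{\rho_j}$.

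The error $g^\delta:=F^\delta(D^2U^\delta)$ tends to zero smoothly on compact subsets of $\cN_{\rho_j}$. On $\cN_{\rho_{j+1}}$ it vanishes outside the compact set
\begin{equation*}
\mathcal K':=\cN_{\rho_{j+1}}\cap\supp\chi\cap\{|D^2U_j|\ge j+2\}.
\end{equation*}
Let $\cN'$ be the part of the interior of $\cN_{\rho_j}$ where $|D^2U_j|>j+1$. Take a tubular neighborhood $\mathcal O\subseteq\{|M|>j+1\}$ of $D^2U_j(\cN')$, with projection $\pi:\mathcal O\to\cN'$, and $\omega\in C_c^\infty(\mathcal O)$ equal to $1$ near $D^2U_j(\mathcal K')$. The maps $\pi\circ D^2U^\delta$ converge smoothly to the identity on compact subsets of $\cN'$. For small $\delta$ we may therefore define
\begin{equation*}
P^\delta:=\omega\cdot\big(g^\delta\circ(\pi\circ D^2U^\delta)^{-1}\circ\pi\big).
\end{equation*}
Then $P^\delta\to0$ smoothly, and $P^\delta(D^2U^\delta)=g^\delta$ on $\cN_{\rho_{j+1}}$. The induction continues with $F_{j+1}:=F^\delta-P^\delta$, $U_{j+1}:=U^\delta$ and $E_{j+1}:=E_j+R^\delta$.

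The increments $F_{j+1}-F_j$ and $U_{j+1}-U_j$ are smooth and compactly supported. By the choice of $\delta$, they are as small as we please in $C^{j+2}$, and for $j\ge1$ we may also require that $|E_{j+1}-E_j|\le2^{-j}$ on the complex ball of radius $j/2$. With sufficiently small increments, the limits $\widetilde F=\lim F_j=\lim E_j$ and $\widetilde U=\lim U_j$ have all the stated properties.
\end{proof}

\section{A hypersurface of singularities}

Let $k=60$ and $n=6k+6=366$. We write points of $\R^n$ as
\begin{equation*}
X=(x,y),\qquad x=(x^0,\dots,x^5),\quad x^i=(x^i_0,\dots,x^i_{k-1})\in\R^k,\quad y\in\R^6,
\end{equation*}
and set $t:=x^0_1$. Block indices are read modulo $6$, and $\equiv$ denotes congruence modulo $6$. Derivatives in $x^i$ are denoted by $D_i$. For a large integer $L$, define
\begin{equation*}
f:=\sum_{j\ge0}L^{1-j}\cos(L^{41j}x^j_0),\qquad\Sigma:=\{t=f\}.
\end{equation*}
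The function $f$ is independent of $t$ and $y$, and it is H\"older continuous with exponent $1/41$. We regard $\Sigma$ as a subset of either $\R^{6k}$ or $\R^n$.

To measure how close a point is to $\Sigma$, we set $s_0:=t/L$ and $s_{l+1}:=L(s_l-\cos(L^{41l}x_0^l))$. Thus
\begin{equation}\label{sl}
s_l=L^{l-1}t-\sum_{j<l}L^{l-j}\cos(L^{41j}x^j_0)=L^{l-1}(t-f)+\sum_{j\ge l}L^{l-j}\cos(L^{41j}x^j_0).
\end{equation}
For $x\notin\Sigma$, let $J(x)=J(X)$ be the largest $l$ such that $|s_l|\le2$, or $0$ if there is none. By \eqref{sl}, $J$ is locally bounded off $\Sigma$ and tends to infinity at $\Sigma$. On $\Sigma$ we have $|s_l|\le2$ for every $l$. Observe that
\begin{equation}\label{nested}
|s_{l+1}|\le2\quad\text{implies}\quad|s_l-\cos(L^{41l}x_0^l)|\le2/L\le\tfrac14.
\end{equation}
We use the norms $\|(x,y)\|_J:=|(L^{55J}x,L^{54J}y)|$.

\begin{prop}\label{singular}
If $L$ is large enough, there exist $\varphi\in C(\R^n)\cap C^\infty(\R^n\setminus\Sigma)$, a ball $B$ centered on $\Sigma$, and positive constants $c$ and $C_{a,b}$ with the following properties. In (i) and (ii), $X,X'\in B\setminus\Sigma$ and $J=J(X)$.
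\begin{enumerate}
\item[(i)] $|D^2\varphi(X)|\ge cL^{14J}$, and $|D_x^aD_y^b\varphi(X)|\le C_{a,b}L^{(41a+40b-68)J}$ for $a+b\ge2$.
\item[(ii)] The matrix $M=D^2\varphi(X)-D^2\varphi(X')$ satisfies $|M|\ge c\min\{1,\|X-X'\|_J\}$. Its $xx$-block has an eigenvalue at least $c|M|$ and an eigenvalue at most $-c|M|$.
\item[(iii)] At each $X\in\Sigma$, the quotients $|h|^{-2}(\varphi(X+h)+\varphi(X-h)-2\varphi(X))$ are unbounded from above and from below as $h\to0$.
\end{enumerate}
\end{prop}

One difficulty was not mentioned in the introduction. The terms $\varphi_l,\varphi_{l+6},\dots$ are nearly harmonic in the same block, and their contributions to $M$ might cancel. To prevent this, we make the Hessian of $\varphi_l$ record the argument of $\varphi_{l-6}$ in entries reserved for that purpose. The device is modeled on the usual embedding of a solenoid~\cite{Sm}.

\begin{proof}
In this proof, $C$ and $c$ are independent of $L$, while $C_L$ and $c_L$ may depend on it.

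\medskip
\noindent\emph{Step 1. Harmonic profiles.}
\medskip

Let $\T=\R/2\pi\Z$ and $\Gamma:=\{(z_0,s)\in\T\times\R:|s-\cos z_0|\le\frac14\}$. Distances in products of circles and lines are taken in the maximum norm. We call $\zeta=(z,s)\in\T^k\times\R$, with $z=(z_0,\dots,z_{k-1})$, \emph{good} if $(z_0,s)\in\Gamma$.

The representatives $z_0^+\in(-\pi,\pi)$ and $z_0^-\in(0,2\pi)$ of $z_0$ are smooth near $\Gamma\cap\{s\ge-\frac12\}$ and near $\Gamma\cap\{s\le\frac12\}$, respectively. Let $\chi_1$ and $\chi_2$ be smooth functions on $\R$ which pass from the constant $0$ to the constant $1$ within $[-\frac12,-\frac14]$ and $[\frac14,\frac12]$, respectively. Near $\Gamma$, define
\begin{equation*}
\vartheta_a:=\chi_a(s)z_0^++(1-\chi_a(s))z_0^-\quad(a=1,2),\qquad\vartheta_a:=\vartheta_1+s\quad(3\le a<k).
\end{equation*}
Then $\partial_{z_0}\vartheta_a=1$. For each $s$, either $\vartheta_1$ or $\vartheta_2$ is a representative of $z_0$. Hence $(\vartheta_1,\vartheta_2,\vartheta_3)$ is an injective immersion of $\Gamma$. Choose $\alpha_a\in C_c^\infty(\T\times(-2,2))$ such that $\alpha_0=\exp(\sqrt2\,\vartheta_1)$ and $\alpha_a=\exp(\vartheta_a)$, $1\le a<k$, near $\Gamma$. Set
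\begin{equation*}
V(\zeta):=\sum_{a=1}^{k-1}\alpha_a(z_0,s)\cos z_a,\qquad H:=D^2_zV.
\end{equation*}
The entries $H_{ab}$ with $1\le a<b$ vanish. At good points, $H$ is traceless and
\begin{equation*}
-(H_{aa},H_{0a})=\exp(\vartheta_a)\,(\cos z_a,\sin z_a),\qquad 1\le a<k.
\end{equation*}
By compactness,
\begin{equation}\label{Hemb}
|H(\zeta)|\ge c\quad\text{and}\quad|H(\zeta)-H(\zeta')|\ge c\dist(\zeta,\zeta')\quad\text{for good }\zeta,\zeta'.
\end{equation}

Next we regard the $1711$ pairs $(a,b)$ with $1\le a<b\le59$ as the edges of a complete graph. We assign to them distinct powers of two $m_{ab}$, and we select four disjoint sets $\mathcal E_0,\dots,\mathcal E_3$ of $425$ edges each. We identify $\R^{n+1}$ with the space of polynomials $P$ in one variable of degree at most $n$, and define
\begin{equation*}
V_\nu(\zeta;P):=\alpha_0(z_0,s)\sum_{(a,b)\in\mathcal E_\nu}P(m_{ab})\cos(z_a-z_b+m_{ab}),\qquad H_\nu(\zeta)P:=D_z^2V_\nu(\zeta;P).
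\end{equation*}
The matrix $H_\nu(\zeta)P$ is linear in $P$, and it is traceless for good $\zeta$. For $1\le a<b$, its $(a,b)$ entry is $\alpha_0P(m_{ab})\cos(z_a-z_b+m_{ab})$ if $(a,b)\in\mathcal E_\nu$, and zero otherwise. Let $\Pi_\nu$ denote the restriction of a matrix to the entries in $\mathcal E_\nu$. We claim that
\begin{equation}\label{labels}
\Pi_\nu H=0,\qquad\Pi_\nu H_{\nu'}=0\ \ (\nu'\ne\nu),\qquad|\Pi_\nu H_\nu(\zeta)P|\ge c|P|\ \ \text{for good }\zeta.
\end{equation}
Only the inequality needs proof. The edges for which $\cos(z_a-z_b+m_{ab})=0$ contain no cycle, because summing along a cycle would give a nonzero integer in $\frac\pi2\Z$. There are thus at most $58$ such edges. If $\Pi_\nu H_\nu(\zeta)P=0$, then $P$ has at least $425-58=n+1$ roots, so $P=0$. The claim follows by compactness.

Finally, $\T^n$ embeds in $\R^{n+1}$ as an iterated hypersurface of revolution. Using a tubular neighborhood, we fix a smooth, compactly supported map $\iota:\T^n\times\R\to\R^{n+1}$ which is an embedding on $\T^n\times[-2,2]$.

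\medskip
\noindent\emph{Step 2. Definition of $\varphi$, and proof of (i) and (iii).}
\medskip

Define $\gamma$ on $\Z/6\Z$ by
\begin{equation*}
(\gamma(0),\dots,\gamma(5)):=(0,2,4,3,2,1).
\end{equation*}
This is the least cost of reaching a residue from $0$ when a step $+1$ costs $2$ and a step $-1$ costs $1$. Hence $\gamma$ is subadditive. Let $\Theta_l$ be the diagonal matrix which multiplies $y$ by $L^{40l}$ and $x^i$ by
\begin{equation*}
\lambda_{l,i}:=L^{41l-20\gamma(l-i)}.
\end{equation*}
The ratio $\lambda_{l+1,i}/\lambda_{l,i}$ equals $L$ if $l\equiv i$ or $l\equiv i+1$, and it equals $L^{61}$ otherwise. In particular, $\Theta_{l+1}\Theta_l^{-1}$ has integer entries, and $\lambda_{l+6,i}=L^{246}\lambda_{l,i}$. Set
\begin{equation*}
\theta_l:=\Theta_lX\in\T^n,\qquad\xi_l:=(\theta_l,s_l),\qquad\zeta_l:=(L^{41l}x^l,s_l)\in\T^k\times\R,
\end{equation*}
and let $\xi_l:=0$ for $l<0$. Thus $\zeta_l$ consists of some of the components of $\xi_l$. Let $\hat\xi_l$ be obtained from $\xi_l$ by replacing those components by zero. By \eqref{nested}, $\zeta_l$ is good for $l<J(X)$, and for every $l$ if $X\in\Sigma$.

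Let $\nu(l)\in\{0,1,2\}$ be the residue of $\lfloor l/6\rfloor$ modulo $3$. For a small $\delta>0$, we define $\varphi:=\sum_{l\ge0}\varphi_l$, where
\begin{equation*}
\varphi_l:=L^{-68l}\Big(V(\zeta_l)+\delta V_3\big(\zeta_l;\iota(\hat\xi_l)\big)+\delta V_{\nu(l)}\big(\zeta_l;\iota(\xi_{l-6})\big)\Big).
\end{equation*}
The number $\delta$ will be fixed in Step 3, independently of $L$. Until then, the constants do not depend on it. Since $|D^as_l|\le C_aL^{41al}$ for $a\ge1$, we have
\begin{equation}\label{upper}
|D_x^aD_y^b\varphi_l|\le C_{a,b}L^{(41a+40b-68)l},\qquad a,b\ge0.
\end{equation}
Near a point $X\notin\Sigma$, all terms with $l>J(X)$ vanish. Hence $\varphi$ is continuous, it is smooth off $\Sigma$, and it satisfies the upper bounds in (i).

The principal part of $L^{-14l}D_l^2\varphi_l$ is the matrix
\begin{equation*}
\cH_l:=H(\zeta_l)+\delta H_3(\zeta_l)\iota(\hat\xi_l)+\delta H_{\nu(l)}(\zeta_l)\iota(\xi_{l-6}).
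\end{equation*}
If $\zeta_l$ is good and $\delta$ is small, then $\cH_l$ is traceless and $|\cH_l|\ge c$. To describe the other terms, let $\tau_{l,i}$ be the list of the quantities $\lambda_{l,i}^{-a}D_i^as_l$ and $\lambda_{l,i}^{-a}D_i^a\xi_{l-6}$, for $a=1,2$. The chain rule gives
\begin{equation}\label{chain}
D_i^2\varphi_l=L^{14l-40\gamma(l-i)}\,\Phi_{l,i}(\xi_l,\xi_{l-6},\tau_{l,i}),\qquad\Phi_{l,l}(\xi_l,\xi_{l-6},0)=\cH_l.
\end{equation}
Here $\Phi_{l,i}$ is a polynomial of degree two in $\tau_{l,i}$. Its coefficients are bounded and Lipschitz functions of $(\xi_l,\xi_{l-6})$, uniformly in $l$ and $L$.

In the first expression in \eqref{sl}, the only cosines which depend on $x^i$ are those with $j\equiv i$. Moreover,
\begin{equation*}
L^{l-j}\lambda_{j,i}/\lambda_{l,i}\le L^{-240\lfloor(l-j)/6\rfloor}\qquad\text{and}\qquad L^{l-1}/\lambda_{l,0}\le1/L.
\end{equation*}
It follows that
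\begin{equation}\label{tau}
|\tau_{l,i}|\le C,\qquad|\tau_{l,l}|\le C/L.
\end{equation}

Let $B$ be a ball of radius at most $\frac12$, centered on $\Sigma$, such that $J\ge7$ in $B\setminus\Sigma$. For $X\in B\setminus\Sigma$, the formulas \eqref{chain} and \eqref{tau} give
\begin{equation}\label{top}
D_l^2\varphi(X)=L^{14l}\big(\cH_l(X)+O(1/L)\big),\qquad l=J(X)-1.
\end{equation}
Indeed, the earlier terms contribute $O(L^{14l-14})$, and $\varphi_{l+1}$ contributes $O(L^{14l-66})$. This proves the lower bound in (i).

Now let $X\in\Sigma$ and $h=L^{-41l-1}e$, where $e$ is a unit vector in the block $x^l$. We use \eqref{upper}, with derivatives of order three for $\varphi_l$, of order two for the earlier terms, and of order zero for the later ones. The result is
\begin{equation*}
|h|^{-2}\big(\varphi(X+h)+\varphi(X-h)-2\varphi(X)\big)=L^{14l}\big(e\cdot\cH_l(X)e+O(1/L)\big).
\end{equation*}
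Since $\cH_l(X)$ is traceless and $|\cH_l(X)|\ge c$, this proves (iii).

\medskip
\noindent\emph{Step 3. The terms belonging to one block do not cancel.}
\medskip

We turn to (ii). Since $\|\cdot\|_J$ increases with $J$, we may assume that $J(X)\ge J(X')$. Let $M_i$ be the $x^ix^i$-block of $M$. Suppose first that $J(X)\ge J(X')+2$, and let $l=J(X)-1$. Then $|D^2\varphi(X')|\le CL^{14l-14}$. By \eqref{top}, $M_l$ has eigenvalues of both signs of size at least $cL^{14l}$. Since $|M|\le C_LL^{14l}$, (ii) holds in this case.

From now on we assume that $J(X)\le J(X')+1$, and we set $K:=J(X')-1\ge6$. We use primes for quantities evaluated at $X'$. Both $\zeta_l$ and $\zeta_l'$ are good for $l\le K$, and only the terms with $l\le K+2$ contribute to $M$. Write
\begin{equation*}
e_l:=\dist(\xi_l,\xi_l'),\qquad d_l:=e_l+e_{l-6}.
\end{equation*}
We have $e_l\le4$ for $l\le K$. Furthermore, for all $l\ge0$,
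\begin{equation}\label{expand}
e_{l+1}\le L^{61}e_l,\qquad\text{and}\qquad e_l\le e_{l+6}/L\quad\text{if }e_l\le L^{-246}.
\end{equation}
The first inequality follows from the recursions for $\theta_l$ and $s_l$. To see the second, note that a difference of angles of size at most $L^{-246}$ stays of size at most $1$ during the next six steps. Hence $\dist(\theta_j,\theta_j')\le e_{j+1}/L$ for $l\le j<l+6$. We also have $|s_j-s_j'|\le|s_{j+1}-s_{j+1}'|/L+\dist(\theta_j,\theta_j')$. Therefore $e_j\le2e_{j+1}/L$ for these $j$, which suffices.

For each residue $i$, define
\begin{equation*}
S_i:=\sum_{l\le K,\ l\equiv i}L^{14l}d_l,\qquad Y_i:=\sum_{l\le K,\ l\equiv i}L^{14l}(\cH_l-\cH_l').
\end{equation*}
The matrix $Y_i$ is traceless. We claim that
\begin{equation}\label{nocancel}
|Y_i|\ge cS_i.
\end{equation}
In the proof of the claim, all indices satisfy $0\le l\le K$ and $l\equiv i$, and $m$ denotes the largest of them.

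We first discard most of the terms. Since $e_l\le d_{l+6}$, we have
\begin{equation}\label{discard1}
\sum_{l<m}L^{14l}e_l\le L^{-84}S_i.
\end{equation}
Let $l_1$ be the largest index with $e_{l_1-6}>L^{-246}$, and let $\mathcal I$ consist of the nonnegative numbers among $l_1$, $l_1-6$ and $l_1-12$. If there is no such index, let $l_1=-1$, so that $\mathcal I$ is empty. For $l>l_1$ we have $e_{l-6}\le e_l/L$ by \eqref{expand}, while
\begin{equation*}
\sum_{l\le l_1-18}L^{14l}e_{l-6}\le8L^{14l_1-252}\le8L^{-6}L^{14l_1}e_{l_1-6}
\end{equation*}
whenever this sum is not empty. Consequently,
\begin{equation}\label{discard2}
\sum_{l\notin\mathcal I}L^{14l}e_{l-6}\le2S_i/L.
\end{equation}

Set
\begin{equation*}
R_1:=L^{14m}\dist(\zeta_m,\zeta_m'),\qquad R_2:=L^{14m}\dist(\hat\xi_m,\hat\xi_m')+\sum_{l\in\mathcal I}L^{14l}e_{l-6}.
\end{equation*}
By \eqref{discard1} and \eqref{discard2}, we have $S_i\le R_1+R_2+CS_i/L$ and
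\begin{multline*}
Y_i=L^{14m}\big(H(\zeta_m)-H(\zeta_m')\big)+\delta L^{14m}H_3(\zeta_m)\big(\iota(\hat\xi_m)-\iota(\hat\xi_m')\big)\\
+\delta\sum_{l\in\mathcal I}L^{14l}H_{\nu(l)}(\zeta_l)\big(\iota(\xi_{l-6})-\iota(\xi_{l-6}')\big)+O(\delta R_1+S_i/L).
\end{multline*}
The numbers $\nu(l)$, $l\in\mathcal I$, are distinct. We may therefore apply $\Pi_0,\dots,\Pi_3$ and use \eqref{labels} to get
\begin{equation*}
\delta R_2\le C\big(|Y_i|+\delta R_1+S_i/L\big).
\end{equation*}
The same expansion, together with \eqref{Hemb}, then gives
\begin{equation*}
R_1\le C\big(|Y_i|+\delta R_2+\delta R_1+S_i/L\big)\le C\big(|Y_i|+\delta R_1+S_i/L\big).
\end{equation*}
We now fix $\delta$ so small that the term $C\delta R_1$ can be absorbed. It follows that $S_i\le C(|Y_i|+S_i/L)$, which yields \eqref{nocancel} for large $L$.

\medskip
\noindent\emph{Step 4. Choice of a dominant block.}
\medskip

We compare $M_i$ with $Y_i$ by means of \eqref{chain}. By \eqref{sl},
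\begin{equation*}
|\tau_{l,i}-\tau_{l,i}'|\le C\sum_{j<l,\ j\equiv i}L^{l-j}\frac{\lambda_{j,i}}{\lambda_{l,i}}\,e_j.
\end{equation*}
The prefactor in \eqref{chain} is $L^{-68l}\lambda_{l,i}^2$, and for $j\equiv i$ we have $\lambda_{j,i}=L^{41j}$ and $\lambda_{l,i}\le L^{61(l-j)}\lambda_{j,i}$. The variation of $\tau_{l,i}$ thus changes $D_i^2\varphi_l$ by at most
\begin{equation*}
C\sum_{j<l,\ j\equiv i}L^{-6(l-j)}L^{14j}e_j.
\end{equation*}
The variation of $(\xi_l,\xi_{l-6})$ changes it by at most $CL^{14l-40\gamma(l-i)}d_l$. If $l\equiv i$, this second change differs from $L^{14l}(\cH_l-\cH_l')$ by at most $CL^{14l-1}d_l$, because of \eqref{tau}. For the last two terms of the series, \eqref{expand} gives
\begin{equation}\label{last}
L^{14(K+r)}d_{K+r}\le L^{75r}L^{14K}d_K\le L^{75r}S_K,\qquad r=1,2.
\end{equation}
Summing over $l\le K+2$, we obtain
\begin{equation}\label{errors}
|M_i-Y_i|\le\frac CLS_i+C\sum_{i'\ne i}L^{-40\gamma(i'-i)}S_{i'}+C\sum_{r=1}^2L^{75r-40\gamma(K+r-i)}S_K.
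\end{equation}

Choose the residue $i$ which maximizes $L^{-39\gamma(i-K)}S_i$. By the subadditivity of $\gamma$,
\begin{equation*}
S_{i'}\le L^{39\gamma(i'-i)}S_i\quad\text{for all }i',\qquad S_K\le L^{-39\gamma(i-K)}S_i.
\end{equation*}
Each term of the first sum in \eqref{errors} is therefore at most $S_i/L$. For $r=1,2$, subadditivity also gives $\gamma(K+r-i)\ge2r-\gamma(i-K)$. Hence each term of the second sum is at most $L^{-5r+\gamma(i-K)}S_i\le S_i/L$. We conclude that $|M_i-Y_i|\le CS_i/L$. Since $Y_i$ is traceless and satisfies \eqref{nocancel}, for large $L$ the matrix $M_i$ has an eigenvalue at least $cS_i$ and an eigenvalue at most $-cS_i$.

To bound the full matrix $M$, we apply the chain rule again, now dividing all derivatives of order $a$ by $L^{41al}$. By \eqref{sl},
\begin{equation*}
L^{-41al}\,|D^as_l(X)-D^as_l(X')|\le\sum_{j<l}L^{-40(l-j)}e_j,\qquad a=1,2,
\end{equation*}
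and the same bound holds with $s_{l-6}$ in place of $s_l$. Using \eqref{last} and the choice of $i$, we find
\begin{equation*}
|M|\le C\sum_{l\le K+2}L^{14l}\Big(d_l+\sum_{j<l}L^{-40(l-j)}e_j\Big)\le C\sum_{l\le K+2}L^{14l}d_l\le C_LS_i.
\end{equation*}
This proves the assertion about eigenvalues in (ii).

Since $|M|\ge cS_i$, we have also shown that $L^{14l}e_l\le C_L|M|$ for every $l\le K$. Thus either $|M|\ge c_L$, or $e_l\le L^{-61}$ for all $l\le K$. Consider the second case. If $|\Theta_l(X-X')|_\infty\le1$ for some $l\le K$, then this number equals $\dist(\theta_l,\theta_l')\le e_l$, and hence $|\Theta_{l+1}(X-X')|_\infty\le1$. The hypothesis holds for $l=0$ by the choice of $B$. By induction, $e_K\ge|\Theta_K(X-X')|_\infty$. As $J\le K+2$, we deduce that
\begin{equation*}
|M|\ge c_LL^{14K}|\Theta_K(X-X')|\ge c_L\|X-X'\|_J.
\end{equation*}
This completes the proof of (ii).
\end{proof}

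\section{The failure of unique continuation}

The proof of Theorem~\ref{main} has four steps. We first construct a function $w$ which vanishes to second order at $\Sigma$, and whose Hessian vanishes nowhere else nearby. We then show that $D^2w(X)$ and the tangent space to the image of $D^2\varphi$ at $D^2\varphi(X)$ span a space of uniformly indefinite matrices. This allows us to apply Proposition~\ref{extend} to a set which contains the Hessians of both $\varphi$ and $\varphi+w$. Finally, we make the operator analytic and verify the equation on $\Sigma$.

\begin{proof}[Proof of Theorem~\ref{main}]
We first take $n=366$. Fix a large $L$, and let $\varphi$ and $B$ be as in Proposition~\ref{singular}. From now on, constants may depend on $L$. Dependence on a further small parameter $\eta\in(0,1)$ is indicated until $\eta$ is fixed in Step 2.

\medskip
\noindent\emph{Step 1. Construction of the perturbation.}
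\medskip

For $x\in\R^{6k}\setminus\Sigma$, let $r(x):=r_{J(x)}$, where $r_j:=L^{-41(j+4)}$. If $J(x)=j$, then $|s_{j+2}(x)|>L$, and $|s_{j-1}(x)|\le\frac54$ when $j\ge1$. Since $|Ds_l|\le2L^{41l}$, it follows that
\begin{equation}\label{slow}
|x'-x|\le2r(x)\quad\text{implies}\quad x'\notin\Sigma\ \text{ and }\ |J(x')-J(x)|\le1.
\end{equation}
Let $\ep_0:=L^{-83}$. For each $j$ choose a maximal $\ep_0r_j$-separated subset of $\{J=j\}$, and let $\mathcal P$ be the union of these sets. To each $x\notin\Sigma$ we assign a point $p(x)\in\mathcal P$ with $J(p(x))=J(x)$ and $|x-p(x)|\le\ep_0r(x)$, taking $p(x)=x$ if $x\in\mathcal P$. By \eqref{slow}, the balls $B(p,r(p))$, $p\in\mathcal P$, form a locally finite cover of $\R^{6k}\setminus\Sigma$ with bounded overlap.

Call $p,p'\in\mathcal P$ adjacent if $|p-p'|\le\frac14\min\{r(p),r(p')\}$. If $|x-x'|\le\ep_0r(x)$, then $p(x)$ and $p(x')$ are adjacent or equal, again by \eqref{slow}. Let $h(p)$ be the distance, in this graph, from $p$ to $\mathcal P\cap\{J=0\}$. It is finite, because we can reach $\{J=0\}$ by moving away from $\Sigma$ in the $t$ direction. We have $h(p)\ge J(p)$. By subdividing the segment from $p$ to $x$, we also see that $|h(p)-h(p(x))|\le C_0$ whenever $|x-p|\le r(p)$, for a constant $C_0$.

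For $e\in\R^n$, write $\varphi_e=e\cdot D\varphi$, and let $T_e=T_e(X)$ be the $xx$-block of $D^2\varphi_e(X)$, extended by zero. We let $X'\to X$ in Proposition~\ref{singular}(ii) and use part (i). For $X\in B\setminus\Sigma$ and $J=J(X)$, this shows that $T_e$ is $c$-indefinite and
\begin{equation}\label{tangent}
|T_e|\ge c\|e\|_J,\qquad|D^2\varphi_e(X)-T_e|\le CL^{-J}\|e\|_J.
\end{equation}
By Proposition~\ref{indef}(ii), there is a matrix $A_0=A_0(X)\in\mathcal S_{6k}$ which is orthogonal to every $T_e(X)$ and satisfies $I\le A_0\le\Lambda_0I$, with $\Lambda_0$ independent of $X$.

Let $\beta(x):=\exp(-\mu/(1-|x|^2))$ for $|x|<1$, and $\beta(x):=0$ otherwise. For $\ep_0\le|x|<1$ and $I\le A_0\le\Lambda_0I$, a computation gives
\begin{equation}\label{barrier}
\tr(A_0D^2\beta)\ge\frac{4\mu^2\ep_0^2-(8+2n)\mu\Lambda_0}{(1-|x|^2)^4}\,\beta\ge\beta,
\end{equation}
once we fix $\mu$ large enough.

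Let $\omega_1,\omega_2,\omega_3$ be unit vectors in $\R^2$ with sum zero, and let $E(z):=\sum_a\cos(\omega_a\cdot z)$. Then $E$ is periodic and $\Delta E=-E$. The matrices $\omega_a\otimes\omega_a$ are linearly independent, and the three cosines never vanish together, because their arguments add up to zero. Hence $|D^2E|\ge c$ on $\R^2$.

Write $y=(y^0,y^1,y^2)$ with $y^j\in\R^2$, these indices being read modulo $3$. Off $\Sigma$, define
\begin{equation*}
W_j(x):=\sum_{p\in\mathcal P,\ J(p)=j}\eta^{h(p)}\beta\Big(\frac{x-p}{r_j}\Big),\qquad W:=\sum_jW_j,
\end{equation*}
and
\begin{equation*}
w(X):=\sum_jr_j^2\,W_j(x)\,E(y^j/r_j),\qquad N:=\frac{D^2w}{W}.
\end{equation*}
Let $X=(x,y)\in B\setminus\Sigma$ and $J=J(x)$. Then $0<W(x)\le C\eta^{J-1}$, and for $p\in\mathcal P$ we have
\begin{equation}\label{weights}
\eta^{h(p)}\le
\begin{cases}
C\eta^{-C_0}W(x)&\text{if }|x-p|\le r(p),\\
C\eta W(x)&\text{if }|x-p|\le\ep_0r(p).
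\end{cases}
\end{equation}
The first bound comes from the term of $W$ corresponding to $p(x)$. For the second, note that $h(p)\ge1$, so $p$ is adjacent to a point $p'$ with $h(p')=h(p)-1$. Then $|x-p'|\le\frac12r(p')$, and we use the term corresponding to $p'$.

Only the indices $j=J-1,J,J+1$ contribute to $w$ near $X$, and they involve different components $y^j$. From this fact and \eqref{weights} we obtain
\begin{equation}\label{Nbounds}
|N_{yy}|\ge c,\qquad|D^aw|\le C_{a,\eta}\,r^{2-a}W,\qquad|D^aN|\le C_{a,\eta}L^{41aJ}\quad(a\ge0),
\end{equation}
where $N_{yy}$ is the $yy$-block of $N$. It is important that $c$ does not depend on $\eta$.

\medskip
\noindent\emph{Step 2. Ellipticity at a point.}
\medskip

Fix $X\in B\setminus\Sigma$, and let $Q_j:=r_j^2\tr(A_0(X)D^2W_j(x))$. By \eqref{barrier} and the second line of \eqref{weights}, we have $Q_j\ge W_j-C\eta W$. On the other hand, $|D^2\beta|\le C_\eta\beta+\eta^{C_0+1}$, so the first line of \eqref{weights} gives $Q_j\le C_\eta W_j+C\eta W$. Hence for $j=J-1,J,J+1$ there are numbers $a_j\in[1,C_\eta]$ such that
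\begin{equation*}
|Q_j-a_jW_j|\le C\eta W.
\end{equation*}
Let $A\in\Sy$ be the block diagonal matrix which equals $A_0(X)$ in the $x$ variables and $a_jI$ in the variables $y^j$. Then $I\le A\le C_\eta I$, $\tr(AT_e)=0$, and
\begin{equation*}
|\tr(AN)|=\frac1W\Big|\sum_j(Q_j-a_jW_j)E(y^j/r_j)\Big|\le C\eta.
\end{equation*}
For $\sigma\in\R$, the $yy$-block shows that $|T_e+\sigma N|\ge c|\sigma|$. We may therefore fix $\eta$ so small that
\begin{equation*}
|\tr(A(T_e+\sigma N))|\le\tfrac12|T_e+\sigma N|\quad\text{for all }e\in\R^n,\ \sigma\in\R.
\end{equation*}
By Proposition~\ref{indef}(i), the matrix $T_e+\sigma N$ is $c$-indefinite. Its norm is at least $c(|T_e|+|\sigma|)$, since $N$ is bounded. In view of \eqref{tangent}, if $J=J(X)$ is large enough, then
\begin{equation}\label{span}
D^2\varphi_e(X)+\sigma N(X)\ \text{ is $c$-indefinite, with norm at least }\ c(\|e\|_J+|\sigma|).
\end{equation}

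\medskip
\noindent\emph{Step 3. A smooth operator.}
\medskip

Define $\Psi(X,\sigma):=D^2\varphi(X)+\sigma N(X)$. Let $B_{2\rho}$ be a small ball concentric with $B$, so that $J$ is as large as we please in $B_{2\rho}\setminus\Sigma$. For a small $\sigma_0\in(0,1)$, set
\begin{equation*}
\cZ:=\{\Psi(X,\sigma):X\in B_{2\rho}\setminus\Sigma,\ |\sigma|\le\sigma_0\}.
\end{equation*}
Fix $X\in B_{2\rho}\setminus\Sigma$ and let $J=J(X)$. If $\|e\|_J\le1$, then $X+e\in B\setminus\Sigma$ and $|J(X+e)-J|\le1$, by \eqref{slow}. On this set, we measure derivatives in $e$ with respect to the norm $\|\cdot\|_J$. By Proposition~\ref{singular}(i) and \eqref{Nbounds}, the derivatives of order $a\ge1$ of $D^2\varphi(X+e)$ are $O(L^{-14(a-1)J})$, and those of $N(X+e)$ are $O(L^{-13aJ})$. In particular, for $\|e\|_J\le1$ and $|\sigma|,|\sigma'|\le2$,
\begin{equation}\label{taylor}
\Psi(X+e,\sigma')-\Psi(X,\sigma)=D^2\varphi_e(X)+(\sigma'-\sigma)N(X)+O(L^{-13J}\|e\|_J).
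\end{equation}

We claim that the difference of two points $\Psi(X,\sigma)$ and $\Psi(X',\sigma')$ of $\cZ$ is $c$-indefinite, and that
\begin{equation}\label{separated}
|\Psi(X,\sigma)-\Psi(X',\sigma')|\ge c\min\{1,\|X-X'\|_J+|\sigma-\sigma'|\}.
\end{equation}
If $\|X-X'\|_J\ge1$, this follows from Proposition~\ref{singular}(ii), once $\sigma_0$ is fixed small enough, independently of $\rho$. If $\|X-X'\|_J\le1$, it follows from \eqref{span} and \eqref{taylor}, provided that $\rho$ is small.

Thus $\cZ$ satisfies hypothesis (a) of Proposition~\ref{extend}. For $Z=\Psi(X,\sigma)$, consider the map
\begin{equation*}
\Psi_Z(x',y',\sigma'):=\Psi\big(X+(L^{-55J}x',L^{-54J}y'),\,\sigma+\sigma'\big)
\end{equation*}
on the unit ball of $\R^{n+1}$. It satisfies hypothesis (b), by the derivative bounds above together with \eqref{span}, \eqref{taylor} and \eqref{separated}. We obtain a smooth, uniformly elliptic operator $F_0$, with bounded derivatives, which vanishes on $\cZ$.

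We also take $\rho$ so small that $W\le\sigma_0$ in $B_{2\rho}\setminus\Sigma$. Since $D^2(\varphi+w)(X)=\Psi(X,W(x))$, we have
\begin{equation*}
F_0(D^2\varphi)=0=F_0(D^2(\varphi+w))\quad\text{in }B_{2\rho}\setminus\Sigma.
\end{equation*}

\medskip
\noindent\emph{Step 4. The analytic operator and the two solutions.}
\medskip

Let $\Omega^\pm:=B_{2\rho}\cap\{\pm(t-f)>0\}$. Let $\cN$ be the disjoint union of $\Omega^-$ and two copies of $\Omega^+$. Define $U:=\varphi$ on $\Omega^-$ and on the first copy of $\Omega^+$, and $U:=\varphi+w$ on the second copy. By \eqref{separated} and the positivity of $W$, the map $D^2U$ is an injective immersion. It is proper on each $\cN_r$, since $|D^2U|\to\infty$ at $\Sigma$ by Proposition~\ref{singular}(i). We apply Proposition~\ref{analytic} to $F_0$ and $U$, with
\begin{equation*}
\ep(X):=c_1\dist(X,\Sigma)^2\,W(x)
\end{equation*}
and a small $c_1>0$. This gives an operator $F$ satisfying (F1) and (F3), and a function $\widetilde U$.

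In $B_\rho$, define $u=v=\widetilde U$ on $\Omega^-$ and $u=v=\varphi$ on $\Sigma$. On $\Omega^+$, let $u$ and $v$ be the restrictions of $\widetilde U$ to the first and second copy, respectively. Both functions are smooth solutions of \eqref{Feq} in $B_\rho\setminus\Sigma$. By \eqref{slow} we have $r\le\dist(\cdot,\Sigma)$, so \eqref{Nbounds} gives
\begin{equation}\label{close}
|D^a(u-\varphi)|+|D^a(v-\varphi)|\le C\dist(\cdot,\Sigma)^{2-a}\,W\quad\text{in }B_\rho\setminus\Sigma,\qquad a=0,1,2.
\end{equation}
Since $W\to0$ at $\Sigma$, the functions $u-\varphi$ and $v-\varphi$ belong to $C^2(B_\rho)$. Hence $u$ and $v$ are continuous, $u-v\in C^2(B_\rho)$, and both $u$ and $v$ have property (iii) of Proposition~\ref{singular}. It follows that neither is twice differentiable at a point of $\Sigma$, and that no $C^2$ function touches either of them from above or from below at such a point. The viscosity inequalities on $\Sigma$ are therefore vacuous, and $u$ and $v$ are viscosity solutions of \eqref{Feq} in $B_\rho$.

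By construction, $u=v$ on $B_\rho\cap\{t\le f\}$. If $c_1$ is small, then \eqref{Nbounds} gives
\begin{equation*}
|D^2v-D^2u|\ge|D^2w|-2\ep\ge cW>0\quad\text{in }B_\rho\cap\{t>f\}.
\end{equation*}

It remains to normalize. We move the center of the ball to the origin, rename $t$ as the last coordinate, and rescale by $u\mapsto\rho^{-2}u(\rho\,\cdot)$, and likewise for $v$. To obtain (F2), we choose $M_0$ with $F(M_0)=0$, replace $F$ by $F(\cdot+M_0)$, and subtract $\frac12X\cdot M_0X$ from both solutions. This proves the theorem for $n=366$.

For $n>366$, we let $u$, $v$ and $f$ be independent of the additional variables. We use the operator $F(M')+\tr M''$, where $M'$ and $M''$ are the diagonal blocks of $M$ corresponding to the old and the new variables. The equation holds classically off the graph, and there are still no test functions on it.
\end{proof}

\end{document}
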